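\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\Oinf}{\mathcal O(\lambda^{-\infty})}

\begin{document}

\title[Point spectrum of negatively curved coverings]{Point spectrum of negatively curved coverings and integrality of $L^2$-kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a periodic operator of Laplace type on the universal cover of any closed negatively curved manifold has only finitely many $L^2$-eigenvalues. The Laplace--Beltrami operator has none if the metric is close to a locally symmetric one. For the finiteness it suffices that there are no conjugate points and that the fundamental group is hyperbolic. We also show, using a theorem of Bunina, Miasnikov and Muliarchyk, that the $L^2$-kernel of every elliptic operator on a covering with torsion-free hyperbolic deck group has integer von Neumann dimension.
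\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

A Schr\"odinger operator with periodic potential on $\mathbb R^n$ has no square integrable eigenfunction. Thomas \cite{Th} proved this by analytic continuation in the quasi-momentum, and \cite{Ku} surveys the later developments. For other coverings of closed manifolds the statement can fail, as the examples of Kobayashi, Ono and Sunada \cite{KOS} show. Moreover, the method of Thomas requires an essentially abelian deck group.

On simply connected manifolds of negative curvature, eigenvalues have been excluded under additional geometric conditions by Xavier \cite{Xa}, Donnelly and Garofalo \cite{DG}, and Ballmann, Mukherjee and Polymerakis \cite{BMP}. Some condition is necessary. Donnelly \cite{Don} found a negatively curved example with an embedded eigenvalue. Jitomirskaya and Liu \cite{JL} constructed metrics whose radial curvature tends to $-1$ and whose eigenvalues are dense in the essential spectrum. These examples do not cover closed manifolds.

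For a covering with deck group $\Gamma$, Atiyah \cite{At} measured the $L^2$-kernel of an elliptic operator by a real number $\dim_\Gamma$. He asked which values occur for harmonic forms. By Dodziuk \cite{Dod} this is a question about finite matrices over $\mathbb Z[\Gamma]$. The values are integers for free groups \cite{Li}, and they can be irrational in general \cite{Au}. Recently Bunina, Miasnikov and Muliarchyk \cite{BMM} proved integrality for matrices over torsion-free subgroups of hyperbolic groups.

A general elliptic operator has no combinatorial model. Its isolated eigenvalues can be treated through projections in the reduced group $C^*$-algebra, as in the work of Sunada and Br\"uning \cite{Su,BS}. That argument does not apply to eigenvalues embedded in the continuous spectrum.

We now fix our setting. Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, and let $X\to M$ be a connected Galois covering with group $\Gamma$. Objects on $M$ and their lifts to $X$ are denoted by the same letter. Let $E\to M$ be a Hermitian vector bundle, $\nabla$ a Hermitian connection, and $V$ a smooth self-adjoint endomorphism of $E$. The \emph{operator of Laplace type} associated with $(g,\nabla,V)$ is
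\begin{equation}\label{e.H}
H=\nabla^*\nabla+V \quad\text{on } L^2(X,E).
\end{equation}
It is essentially self-adjoint on compactly supported smooth sections. Examples are Schr\"odinger operators, Hodge Laplacians and squares of Dirac operators. The total multiplicity of its point spectrum is
\begin{equation}\label{e.m}
m(H)=\sum_{s\in\mathbb R}\dim_\Gamma\Ker(H-s)\in[0,\infty].
\end{equation}
Kernels are always taken in $L^2(X,E)$. The number $m(H)$ vanishes exactly when $H$ has no eigenvalue.

The results recalled above leave the following old question open.

\begin{prob}\label{p.main}
Let $X$ be the universal cover of a closed manifold of negative sectional curvature. Can the Laplace--Beltrami operator $\Delta$ of $X$ have an $L^2$-eigenfunction?
\end{prob}

In this generality we know of no published result that excludes even a dense set of eigenvalues. For our main theorem we \textbf{assume} that
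\begin{equation}\label{e.hyp}
\begin{gathered}
X \text{ is the universal cover of } M,\\
g \text{ has no conjugate points, and } \Gamma=\pi_1(M) \text{ is word-hyperbolic.}
\end{gathered}
\end{equation}
This holds in negative curvature. It also holds in nonpositive curvature when $X$ contains no flat plane (cf. \cite[III.H.1.5]{BH}).

\begin{thm}\label{t.main}
Assume \eqref{e.hyp}, and let $H$ be an operator of Laplace type.

{\rm(1)} The operator $H$ has finitely many eigenvalues, and the $\Gamma$-dimension of each eigenspace is an integer. In particular $m(H)<\infty$.

{\rm(2)} We have $m(H')\le m(H)$ for the operators $H'$ associated with all triples $(g',\nabla',V')$ in a $C^\infty$-neighborhood of $(g,\nabla,V)$.
\end{thm}

For operators of Laplace type, part (1) is optimal (see Remark \ref{r.sharp}). By part (2), the absence of eigenvalues is an open condition. This answers Problem \ref{p.main} near the locally symmetric metrics, in every dimension.

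\begin{cor}\label{c.sym}
Let $(M,g_0)$ be a closed real, complex, quaternionic or Cayley hyperbolic manifold. For every metric $g$ in a $C^\infty$-neighborhood of $g_0$, the following hold on the universal cover.

{\rm(1)} The operator $\Delta_g$ has no eigenvalue. The same is true of $\Delta_g+V$ for all real $V$ in a neighborhood of $0$ in $C^\infty(M)$.

{\rm(2)} The Hodge Laplacian has no nonzero eigenvalue in any degree.

{\rm(3)} If $M$ is spin and is not complex hyperbolic of even complex dimension, the Dirac operator has no eigenvalue.
\end{cor}

We do not solve Problem \ref{p.main} for all metrics. Far from the locally symmetric ones, our results leave room for finitely many eigenvalues.

The integrality in Theorem \ref{t.main} needs no condition on the metric. It is a case of the next theorem, which settles Atiyah's integrality question for arbitrary elliptic operators when the deck group is torsion-free hyperbolic.

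\begin{thm}\label{t.int}
Let $X\to M$ be a Galois covering whose group $\Gamma$ is a subgroup of a word-hyperbolic group $G$. Let $D$ be the lift of a differential operator on $M$ with injective principal symbol. If $\Gamma$ is torsion-free, then
\begin{equation}
\dim_\Gamma\Ker D\in\mathbb Z .
\end{equation}
In general $\dim_\Gamma\Ker D\in N_G^{-1}\mathbb Z$, for a positive integer $N_G$ depending only on $G$.
\end{thm}

The hard group-theoretic input for Theorem \ref{t.int} is due to \cite{BMM}, and we state it as Theorem \ref{t.BMM}. We reach it from $D$ by means of Atiyah's almost local parametrix \cite{At} and a Schur complement. The resulting equations decay exponentially but do not have finite support, so it is essential that \cite{BMM} allows such equations.

To prove Theorem \ref{t.main} we split the sum \eqref{e.m} into large and bounded eigenvalues. For the large ones we establish the estimate
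\begin{equation}\label{e.key}
\dim_\Gamma\Ker(H-s)=\mathcal O(s^{-\infty})\qquad (s\to\infty),
\end{equation}
which is independent of \cite{BMM}. An integer smaller than $1$ vanishes, so there are no large eigenvalues.

B\'erard's method \cite{Be} follows waves of frequency $\lambda=\sqrt s$ for a time of order $\log\lambda$. It bounds the left side of \eqref{e.key} only by $\lambda^{n-1}/\log\lambda$. We need times of order $\lambda^N$, for which no parametrix is available. Instead we separate the outgoing part of the wave operator at one fixed time, in the spirit of Enss \cite{En}. By hyperbolicity, an outgoing step can only be followed by an outgoing step. The errors then grow linearly, and not exponentially, under iteration.

The paper has three sections. Section \ref{s.int} proves Theorem \ref{t.int} and applies it to $L^2$-Hodge numbers. Section \ref{s.high} proves \eqref{e.key}, uniformly in the coefficients. Section \ref{s.low} deals with the bounded eigenvalues and deduces Theorem \ref{t.main} and Corollary \ref{c.sym}.

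\section{Von Neumann dimensions and integrality of $L^2$-kernels}\label{s.int}

Throughout this section $\Gamma$ is a subgroup of a word-hyperbolic group $G$, and $|\cdot|$ is a word length of $G$. We do not assume \eqref{e.hyp}.

Section \ref{ss.dim} collects the properties of $\dim_\Gamma$ that we use, and Section \ref{ss.BMM} states the result of \cite{BMM}. In Section \ref{ss.red} we extend that result to equations with compact operators as coefficients. In Section \ref{ss.ell} we apply the extension to elliptic operators.

\subsection{Von Neumann dimension}\label{ss.dim}

Let $\mathcal K$ be a separable Hilbert space, and let $\Gamma$ act on $\ell^2(\Gamma)\otimes\mathcal K$ by right translations. Every closed invariant subspace $\mathcal N$ has a dimension $\dim_\Gamma\mathcal N\in[0,\infty]$ (cf. \cite[\S1.1]{Lu}). It is countably additive for orthogonal sums and vanishes only for $\mathcal N=0$. If there is an injective bounded equivariant map $\mathcal N\to\mathcal N'$, then
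\begin{equation}\label{e.mono}
\dim_\Gamma\mathcal N\le\dim_\Gamma\mathcal N'.
\end{equation}

Let $L_\gamma$ be the left translation by $\gamma$ on $\ell^2(\Gamma)$. For $t>0$, let $\mathcal A_t$ consist of the operators $A=\sum_\gamma L_\gamma\otimes A_\gamma$, with $A_\gamma$ bounded on $\mathcal K$, such that
\begin{equation}
\|A\|_t:=\sum_{\gamma\in\Gamma}e^{t|\gamma|}\|A_\gamma\|<\infty .
\end{equation}
This is a Banach algebra of bounded equivariant operators, since $|\gamma\gamma'|\le|\gamma|+|\gamma'|$. We say that $A$ has \emph{finite support} if only finitely many $A_\gamma$ are nonzero.

Let $\mathcal F\subset X$ be a relatively compact measurable fundamental domain, and put $\mathcal K=L^2(\mathcal F,E)$. The map $u\mapsto\big((\gamma\cdot u)|_{\mathcal F}\big)_{\gamma\in\Gamma}$ identifies $L^2(X,E)$ equivariantly with $\ell^2(\Gamma)\otimes\mathcal K$. If $(u_i)$ is an orthonormal basis of a closed invariant subspace $\mathcal N$, then
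\[
\dim_\Gamma\mathcal N=\int_{\mathcal F}\sum_i|u_i|^2 .
\]
Suppose that the elements of $\mathcal N$ are continuous and satisfy $|u(x)|\le\kappa\|u\|$ for $x\in\mathcal F$. Bessel's inequality then gives
\begin{equation}\label{e.sup}
\dim_\Gamma\mathcal N\le\rk(E)\Vol(M)\,\kappa^2 .
\end{equation}

For $H$ as in \eqref{e.H} and a Borel set $I\subset\mathbb R$, let $\mu_H(I)$ be the $\Gamma$-dimension of the range of the spectral projection $1_I(H)$. Then $\mu_H$ is a measure whose atoms are the eigenvalues of $H$. The standard heat kernel bound $\Tr_\Gamma e^{-tH}\le Ct^{-n/2}$, for $0<t\le1$, implies
\begin{equation}\label{e.weyl}
\mu_H\big((-\infty,\Lambda]\big)\le e\,\Tr_\Gamma e^{-H/\Lambda}\le C'\Lambda^{n/2}\qquad(\Lambda\ge1).
\end{equation}

\subsection{Rows with exponential decay}\label{ss.BMM}

A \emph{row} is a bounded equivariant operator $B=\sum_\gamma L_\gamma\otimes b_\gamma$ from $\ell^2(\Gamma)^k$ to $\ell^2(\Gamma)$, with $b_\gamma\in(\mathbb C^k)^*$. It is \emph{exponentially square-summable} if $\sum_\gamma e^{2t|\gamma|}\|b_\gamma\|^2<\infty$ for some $t>0$.

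\begin{thm}[Bunina--Miasnikov--Muliarchyk {\cite[Cor.~C]{BMM}}]\label{t.BMM}
There is a positive integer $N_G$, depending only on $G$, with the following property. Let $k<\infty$, and let $\mathcal N\subset\ell^2(\Gamma)^k$ be the common kernel of an arbitrary family of exponentially square-summable rows. Then $\dim_\Gamma\mathcal N\in N_G^{-1}\mathbb Z$. If $\Gamma$ is torsion-free, then $\dim_\Gamma\mathcal N\in\mathbb Z$.
\end{thm}

\subsection{Reduction to finitely many components}\label{ss.red}

\begin{prop}\label{p.red}
Let $S$ and $B$ be operators of finite support on $\ell^2(\Gamma)\otimes\mathcal K$. Suppose that the coefficients $S_\gamma$ are compact. Then the conclusions of Theorem \ref{t.BMM} hold for
\[
\mathcal N=\Ker(1-S)\cap\Ker B .
\]
\end{prop}

\begin{proof}
By compactness there is an orthogonal projection $p$ on $\mathcal K$, of finite rank $k$, with $\sum_\gamma\|S_\gamma(1-p)\|\le\frac14$. Put $P=1\otimes p$ and $Q=1-P$. We identify the range of $P$ with $\ell^2(\Gamma)^k$. As $S$ has finite support, $\|SQ\|_t\le\frac12$ for some $t>0$. The Neumann series gives
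\begin{equation}
J:=(1-SQ)^{-1}SP\in\mathcal A_t .
\end{equation}
Set
\begin{equation}\label{e.Nprime}
\mathcal N'=\{v\in\ell^2(\Gamma)^k:\ PJv=v,\ BJv=0\}.
\end{equation}

If $u\in\mathcal N$, then $(1-SQ)u=SPu$, so $u=JPu$ and $Pu\in\mathcal N'$. Conversely, let $v\in\mathcal N'$ and $u=Jv$. Then $Pu=v$ and $(1-SQ)u=Sv=SPu$. Thus $u=Su$, and also $Bu=0$. Hence $P:\mathcal N\to\mathcal N'$ and $J:\mathcal N'\to\mathcal N$ are inverse to each other. By \eqref{e.mono} the two spaces have the same dimension.

Now pair the equations in \eqref{e.Nprime} with the vectors of an orthonormal basis of $\mathcal K$. This exhibits $\mathcal N'$ as the common kernel of a family of rows. Since $PJ-P$ and $BJ$ lie in $\mathcal A_t$, each of these rows satisfies $\sum_\gamma e^{t|\gamma|}\|b_\gamma\|<\infty$. It is therefore exponentially square-summable, and Theorem \ref{t.BMM} applies to $\mathcal N'$.
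\end{proof}

\subsection{Proof of Theorem \ref{t.int}}\label{ss.ell}

The operator $D^*D$ is elliptic, so $D$ has a pseudodifferential left parametrix $R$ on $M$. Following \cite{At}, we cut off the kernel of $R$ to a neighborhood of the diagonal so small that $R$ lifts to a properly supported equivariant operator on $X$. On distributions over $X$ we then have
\begin{equation}\label{e.par}
RD=1-S .
\end{equation}
Here $S$ has a smooth $\Gamma$-invariant kernel supported within bounded distance of the diagonal. The same is true of $DS$ and of $B=(DS)^*DS$.

Under the identification of Section \ref{ss.dim}, the operators $S$ and $B$ have finite support. Their coefficients have bounded kernels on $\mathcal F\times\mathcal F$, so they are compact.

If $u\in L^2(X,E)$ and $Du=0$, then $u=Su$ by \eqref{e.par}, and so $Bu=0$. Conversely, if $u=Su$ and $Bu=0$, then $Du=DSu=0$. Therefore $\Ker D=\Ker(1-S)\cap\Ker B$, and Proposition \ref{p.red} proves the theorem. \qed

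\begin{cor}\label{c.int}
Suppose that $\Gamma$ is torsion-free.

{\rm(1)} For any metric on $M$, an operator of Laplace type on $X$ has $\mathcal O(\Lambda^{n/2})$ distinct eigenvalues below $\Lambda$.

{\rm(2)} If $M$ is a Hermitian complex manifold, the $L^2$-Hodge numbers $h^{p,q}_{(2)}$ of $X$, with coefficients in any Hermitian holomorphic vector bundle over $M$, are integers.

{\rm(3)} If $M$ is K\"ahler, the $L^2$-Betti numbers of $X$ in odd degrees are even integers.
\end{cor}

\begin{proof}
Theorem \ref{t.int}, applied to $H-s$, shows that every atom of $\mu_H$ has mass at least $1$. So (1) follows from \eqref{e.weyl}. For (2), apply Theorem \ref{t.int} to $\bar\partial+\bar\partial^*$ restricted to $(p,q)$-forms. In the K\"ahler case we have $b^{(2)}_k=\sum_{p+q=k}h^{p,q}_{(2)}$ and $h^{p,q}_{(2)}=h^{q,p}_{(2)}$ (cf. \cite{Gr}). This gives (3).
\end{proof}

\section{Contribution of the large eigenvalues}\label{s.high}

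For the rest of the paper we \textbf{assume} \eqref{e.hyp}. By the Cartan--Hadamard theorem, $X$ is diffeomorphic to $\mathbb R^n$ and all its geodesics are minimizing. In particular $\Gamma$ is torsion-free.

We state the estimate in Section \ref{ss.state}. In Section \ref{ss.wave} we introduce an averaged wave operator, and in Section \ref{ss.out} we separate its outgoing part. Section \ref{ss.iter} iterates this operator and proves the estimate. The proof of one local lemma is postponed to Section \ref{ss.local}.

\subsection{A uniform bound for the multiplicities}\label{ss.state}

Let $(g_j,\nabla_j,V_j)$ be a sequence converging to $(g,\nabla,V)$ in $C^\infty$ on $M$, and let $H_j$ be the associated operators. The sequence may be constant. The metrics $g_j$ may have conjugate points.

\begin{thm}\label{t.high}
There is $j_0$ with the following property. For every $N$ there are $C$ and $s_0$ such that
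\begin{equation}
\dim_\Gamma\Ker(H_j-s)\le Cs^{-N}\qquad\text{for all } j\ge j_0,\ s\ge s_0 .
\end{equation}
\end{thm}

After adding one constant to all potentials, we may suppose $V,V_j\ge1$. We may also suppose $g_j\ge g/4$. We write $s=\lambda^2$ with $\lambda\ge1$.

Norms refer to the $L^2$-structure of $g_j$, and these structures are uniformly equivalent. For operators $A$ depending on $j$ and $\lambda$, we write $A=\Oinf$ if there is $j_0$ such that $\|A\|\le C_N\lambda^{-N}$ for all $N$, all $\lambda\ge1$ and all $j\ge j_0$.

Distances and geodesics refer to the limit metric $g$ unless we say otherwise, and geodesics have unit speed. The space $(X,d)$ is geodesic and quasi-isometric to $\Gamma$. Hence there is $\delta\ge0$ such that
\begin{equation}\label{e.four}
d(o,y)+d(x,z)\le\max\{d(o,x)+d(y,z),\ d(o,z)+d(x,y)\}+2\delta
\end{equation}
for all $o,x,y,z\in X$ (cf. \cite[III.H.1]{BH}). We fix
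\begin{equation}
T=2\delta+8,\qquad I_T=[T-1,T+1].
\end{equation}

\subsection{An averaged wave operator}\label{ss.wave}

Choose a smooth function $\theta\ge0$ supported in the interior of $I_T$, with integral $1$. Put $\rho(\sigma)=\int\theta(t)e^{it\sigma}dt$. Then $\rho$ is a Schwartz function, $|\rho|\le1$ and $\rho(0)=1$. Define
\begin{equation}
U=\rho\big(\sqrt{H_j}-\lambda\big),\qquad
W=2\int\theta(t)e^{-it\lambda}\cos\big(t\sqrt{H_j}\big)\,dt .
\end{equation}
Since $W-U=\rho(-\sqrt{H_j}-\lambda)$, the spectral theorem gives
\begin{equation}\label{e.UW}
\|U\|\le1,\qquad\|W\|\le2,\qquad W-U=\Oinf .
\end{equation}
The wave equation has finite propagation speed (cf. \cite{CGT}). So the kernel of $W$ is supported where
\begin{equation}\label{e.prop}
d(x,y)\le2(T+1).
\end{equation}

The next lemma says that $W$ moves waves along geodesics, and that a second application of $W$ continues in the same direction.

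\begin{lemma}\label{l.local}
Let $\varphi_0,\varphi_1,\varphi_2\in C_c^\infty(X)$.

{\rm(1)} Suppose there is no geodesic $c$ and no $t\in I_T$ with $c(0)\in\supp\varphi_0$ and $c(t)\in\supp\varphi_1$. Then $\varphi_1W\varphi_0=\Oinf$.

{\rm(2)} Suppose there is no geodesic $c$ and no $t,t'\in I_T$ with $c(0)\in\supp\varphi_0$, $c(t)\in\supp\varphi_1$ and $c(t+t')\in\supp\varphi_2$. Then $\varphi_2W\varphi_1W\varphi_0=\Oinf$.
\end{lemma}

\subsection{The outgoing part}\label{ss.out}

Lift a sufficiently fine finite partition of unity from $M$. This gives a smooth partition of unity $(\chi_a)$ on $X$ and points $p_a$, with
\[
0\le\chi_a\le1,\qquad\supp\chi_a\subset B_a:=B(p_a,1).
\]
The group $\Gamma$ permutes the pairs $(\chi_a,p_a)$ with finitely many orbits.

\begin{lemma}\label{l.schur}
Let $A_{ba}$ be operators with $A_{ba}=1_{B_b}A_{ba}1_{B_a}$. Suppose that $A_{ba}=0$ when $d(p_a,p_b)>L$. Then
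\[
\Big\|\sum_{a,b}A_{ba}\Big\|\le C_L\sup_{a,b}\|A_{ba}\| .
\]
\end{lemma}

\begin{proof}
For compactly supported $u$ and $v$ we have
\[
\Big|\Big\langle\sum_{a,b} A_{ba}u,v\Big\rangle\Big|\le\sup_{a,b}\|A_{ba}\|\sum_{d(p_a,p_b)\le L}\|u\|_{L^2(B_a)}\|v\|_{L^2(B_b)} .
\]
Each index has boundedly many partners in the last sum, and the balls $B_a$ have bounded overlap. The Cauchy--Schwarz inequality gives the claim.
\end{proof}

Fix an index $a_0$, and put $\chi=\chi_{a_0}$, $o=p_{a_0}$ and $r(x)=d(o,x)$.

\begin{defn}
The ordered pair $(a,b)$ is \emph{outgoing} if $r(p_b)\ge r(p_a)+3$. We set
\begin{equation}
W_+=\sum_{(a,b)\text{ outgoing}}\chi_bW\chi_a,\qquad
W_-=\sum_{(a,b)\text{ not outgoing}}\chi_bW\chi_a .
\end{equation}
\end{defn}

We have $W=W_++W_-$. By \eqref{e.UW}, \eqref{e.prop} and Lemma \ref{l.schur}, both parts are bounded uniformly in $j$ and $\lambda$. They need not be contractions.

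\begin{prop}\label{p.out}
We have
\begin{equation}\label{e.out}
\chi W_+=0,\qquad W_-\chi=\Oinf,\qquad W_-W_+=\Oinf .
\end{equation}
\end{prop}

\begin{proof}
If $(a,b)$ is outgoing, then $r\ge2$ on $\supp\chi_b$. On $\supp\chi$ we have $r\le1$. This proves the first identity.

By \eqref{e.prop}, $W_-\chi$ is a finite sum of terms $\chi_bW\chi_a\chi$ with $(a,b)$ not outgoing. Suppose that a geodesic of length $t\in I_T$ joins $x\in\supp(\chi_a\chi)$ to $y\in\supp\chi_b$. It is minimizing, so $r(y)\ge t-1\ge6$. Then $r(p_b)\ge5$, while $r(p_a)\le2$. Thus $(a,b)$ is outgoing, a contradiction. Lemma \ref{l.local}(1) now gives the second assertion.

The product $W_-W_+$ is the sum of the terms
\begin{equation}\label{e.term}
\chi_{b'}\,W\,\chi_{a'}\chi_b\,W\,\chi_a,\qquad (a,b)\text{ outgoing},\quad(a',b')\text{ not outgoing}.
\end{equation}
We claim that each term satisfies the hypothesis of Lemma \ref{l.local}(2). If not, there are a geodesic $c$ and $t,t'\in I_T$ such that
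\[
x=c(0)\in B_a,\qquad y=c(t)\in B_b\cap B_{a'},\qquad z=c(t+t')\in B_{b'} .
\]
As $c$ is minimizing, $d(x,y)=t$, $d(y,z)=t'$ and $d(x,z)=t+t'$. We also have $t,t'\ge2\delta+7$. So \eqref{e.four} yields
\begin{equation}
r(x)\ge r(y)+7\qquad\text{or}\qquad r(z)\ge r(y)+7 .
\end{equation}
The first alternative is impossible, because
\[
r(x)\le r(p_a)+1\le r(p_b)-2\le r(y)-1 .
\]
The second gives $r(p_{b'})\ge r(y)+6\ge r(p_{a'})+5$, so that $(a',b')$ is outgoing. This contradiction proves the claim.

By \eqref{e.prop}, the four centers in a nonzero term \eqref{e.term} lie within a fixed distance of one another. Such quadruples form finitely many $\Gamma$-orbits. Since $W$ commutes with $\Gamma$, the norm of a term depends only on its orbit. Hence the bound from Lemma \ref{l.local}(2) is uniform over all terms. Each pair $(a,b')$ occurs in boundedly many nonzero terms, so Lemma \ref{l.schur} gives the third assertion.
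\end{proof}

\subsection{Iteration for polynomially long times}\label{ss.iter}

Put
\begin{equation}
\varepsilon=\max\big\{\|(U-W_+)\chi\|,\ \|(U-W_+)W_+\|\big\}.
\end{equation}
We have $U-W_+=W_-+(U-W)$. So $\varepsilon=\Oinf$, by \eqref{e.UW} and \eqref{e.out}.

\begin{lemma}\label{l.iter}
If $2K\varepsilon\le1$, then $\|\chi U^k\chi\|\le2k\varepsilon$ for $1\le k\le K$.
\end{lemma}

\begin{proof}
Let $e_k=U^k\chi-W_+^k\chi$. Then $e_0=0$ and $\|e_1\|\le\varepsilon$. For $k\ge1$ we have
\begin{equation}
e_{k+1}=Ue_k+\big[(U-W_+)W_+\big]W_+^{k-1}\chi .
\end{equation}
Since $U$ is a contraction, $\|W_+^{k-1}\chi\|\le1+\|e_{k-1}\|$. Therefore
\[
\|e_{k+1}\|\le\|e_k\|+\varepsilon\big(1+\|e_{k-1}\|\big).
\]
By induction, $\|e_k\|\le2k\varepsilon\le1$ for $k\le K$. Finally, $\chi W_+=0$ implies $\chi U^k\chi=\chi e_k$ for $k\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.high}]
Let $\Pi$ be the orthogonal projection onto $\Ker(H_j-\lambda^2)$. For a positive integer $K$, consider
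\begin{equation}
F_K(z)=1+2\operatorname{Re}\sum_{k=1}^{K-1}\Big(1-\frac kK\Big)z^k .
\end{equation}
This function is harmonic and restricts to the Fej\'er kernel on the unit circle. So $F_K\ge0$ on the closed unit disc, and $F_K(1)=K$. As $|\rho|\le1$ and $\rho(0)=1$, the spectral theorem gives $F_K(U)\ge K\Pi$. If $2K^2\varepsilon\le1$, Lemma \ref{l.iter} implies
\begin{equation}
K\|\chi\Pi\|^2\le\|\chi F_K(U)\chi\|\le1+2\sum_{k=1}^{K-1}2k\varepsilon\le2 .
\end{equation}
Given $N'$, take $K=\lceil\lambda^{N'}\rceil$. The condition $2K^2\varepsilon\le1$ holds for large $\lambda$, uniformly in $j\ge j_0$. For such $\lambda$ we obtain
\begin{equation}\label{e.loc}
\|\chi_{a_0}\Pi\|^2\le2\lambda^{-N'} .
\end{equation}

Let $\Omega$ be a bounded open neighborhood of $\overline{\mathcal F}$, and fix an integer $\ell>n/4$. Let $u\in\Ker(H_j-\lambda^2)$. Interior elliptic estimates and the Sobolev inequality give, uniformly in $j$,
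\[
\sup_{\mathcal F}|u|\le C\sum_{i=0}^{\ell}\|H_j^iu\|_{L^2(\Omega)}
\le C'\lambda^{2\ell}\sum_{B_a\cap\Omega\ne\emptyset}\|\chi_au\| .
\]
The last sum is finite, and \eqref{e.loc} applies to each of its indices. By \eqref{e.sup},
\[
\dim_\Gamma\Ker(H_j-\lambda^2)\le C''\lambda^{4\ell-N'} .
\]
As $N'$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Proof of Lemma \ref{l.local}}\label{ss.local}

We first pass to a closed manifold. Choose a ball in $X\cong\mathbb R^n$ that contains the $(2T+3)$-neighborhood of the three supports. Embed a larger ball in the sphere $Y=S^n$, and trivialize $E$ unitarily over it. Using a fixed cut-off function, extend the data $(g_j,\nabla_j,V_j)$ from the smaller ball to $Y$. We do this so that they still converge in $C^\infty$ and the potentials remain at least $1$.

Let $P=P_j$ be the positive square root of the resulting operator on $Y$. By Seeley \cite{Se}, it is a pseudodifferential operator of order $1$ with scalar principal symbol $|\xi|_{g_j}$.

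By finite propagation speed, the operators in the lemma do not change if $W$ is defined on $Y$ instead of $X$. As in \eqref{e.UW}, we may then replace $W$ by $\int\theta(t)e^{-it\lambda}e^{itP}dt$, at the cost of $\Oinf$. Thus
\begin{equation}\label{e.osc}
\varphi_2W\varphi_1W\varphi_0=\iint\theta(t)\theta(t')e^{-i(t+t')\lambda}A(t,t')\,dt\,dt'+\Oinf ,
\end{equation}
where $A(t,t')=\varphi_2e^{it'P}\varphi_1e^{itP}\varphi_0$. With the notation $\varphi[t]=e^{itP}\varphi e^{-itP}$, we have
\begin{equation}\label{e.egorov}
A(t,t')=\Big(\varphi_2\cdot\varphi_1[t']\cdot\varphi_0[t+t']\Big)\,e^{i(t+t')P}.
\end{equation}

By Egorov's theorem (cf. \cite[Ch.~VIII]{Ta}), $\varphi[t]$ is a pseudodifferential operator of order $0$ that depends smoothly on $t$. Its microsupport consists of covectors whose $g_j$-geodesic lies in $\supp\varphi$ at time $t$. Suppose a covector lies in the microsupport of all three factors in the bracket of \eqref{e.egorov}. Its geodesic meets $\supp\varphi_2$, $\supp\varphi_1$ and $\supp\varphi_0$ at the times $0$, $t'$ and $t+t'$. This segment lies in the smaller ball. Run backwards, it is a $g_j$-geodesic of the kind excluded in (2) for $g$.

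The supports and $I_T$ are compact, and the geodesic flows converge. So there is $j_0$ such that no such $g_j$-geodesic exists for $j\ge j_0$. This remains true if the supports are replaced by fixed, slightly larger neighborhoods.

For $j\ge j_0$ the bracket in \eqref{e.egorov} is therefore a smoothing operator that depends smoothly on $(t,t')\in I_T^2$. It absorbs the powers of $P$ that arise when $e^{i(t+t')P}$ is differentiated. Hence $A(t,t')$ is smooth in the operator norm on $L^2$.

The bounds for its derivatives are uniform in $j\ge j_0$. Indeed, the operators $P_j^2\ge1$ are uniformly elliptic, with coefficients bounded in $C^\infty$. So the $P_j$ form a bounded family of pseudodifferential operators, and the groups $e^{itP_j}$ are uniformly bounded on each Sobolev space. Egorov's theorem to a given order comes from finitely many transport equations and Duhamel's formula, and these involve only finitely many seminorms of $P_j$.

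Repeated integration by parts in $t$ in \eqref{e.osc} now proves (2). The same argument with $\varphi_1e^{itP}\varphi_0=\big(\varphi_1\cdot\varphi_0[t]\big)e^{itP}$ proves (1). \qed

\section{Contribution of the bounded eigenvalues}\label{s.low}

We keep the sequence $H_j$ of Section \ref{ss.state} and the normalization $V,V_j\ge1$. In Section \ref{ss.semi} we compare $\mu_{H_j}$ with $\mu_H$ on compact intervals. Section \ref{ss.main} combines this with the two preceding sections, and Section \ref{ss.sym} treats locally symmetric metrics.

\subsection{Semicontinuity on compact intervals}\label{ss.semi}

\begin{lemma}\label{l.semi}
For every compact interval $I\subset(0,\infty)$,
\[
\limsup_{j\to\infty}\mu_{H_j}(I)\le\mu_H(I).
\]
\end{lemma}

\begin{proof}
Multiplication by $(dv_{g_j}/dv_g)^{1/2}$ is an equivariant unitary map between the $L^2$-spaces of $g_j$ and $g$. We use it to let all operators act on one space. The coefficients of their quadratic forms converge uniformly on $X$. So $(1-\epsilon_j)H\le H_j\le(1+\epsilon_j)H$ as forms, with $\epsilon_j\to0$. It follows that
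\[
\eta_j:=\|H_j^{-1}-H^{-1}\|\to0 .
\]

Write $\{s^{-1}:s\in I\}=[\alpha-\beta,\alpha+\beta]$, and put
\[
I_j=\{s>0:\ |s^{-1}-\alpha|\le\beta+\eta_j\}.
\]
Every $u$ in the range of $1_I(H_j)$ satisfies $\|(H^{-1}-\alpha)u\|\le(\beta+\eta_j)\|u\|$. A nonzero vector annihilated by $1_{I_j}(H)$ satisfies the opposite strict inequality. Hence $1_{I_j}(H)$ is injective on the range of $1_I(H_j)$, and \eqref{e.mono} gives $\mu_{H_j}(I)\le\mu_H(I_j)$.

For large $j$ the sets $I_j$ are compact intervals that contain $I$ and converge to it. By \eqref{e.weyl}, $\mu_H$ is locally finite, so $\mu_H(I_j)\to\mu_H(I)$.
\end{proof}

\subsection{Proof of Theorem \ref{t.main}}\label{ss.main}

By Theorem \ref{t.int}, all eigenspaces of $H$ and of $H_j$ have integer dimension. Apply Theorem \ref{t.high} to the sequence $H_j$ and to the constant sequence $H$. It gives $\Lambda>1$ such that these dimensions are smaller than $1$ for $s\ge\Lambda$ and $j\ge j_0$. Therefore
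\begin{equation}\label{e.none}
H\text{ and }H_j\ (j\ge j_0)\text{ have no eigenvalue outside }[1,\Lambda].
\end{equation}
Together with Corollary \ref{c.int}(1), this proves part (1).

The $C^\infty$-topology is metrizable. So for part (2) it suffices to show that $m(H_j)\le m(H)$ for large $j$. The non-atomic part of $\mu_H$ is finite on $[\frac12,\Lambda+1]$. We can thus divide this interval into compact intervals $I^1,\dots,I^L$ with two properties: no endpoint is an eigenvalue of $H$, and each interval has non-atomic mass smaller than $1$.

Let $m^i$ and $m^i_j$ be the total masses of the atoms of $\mu_H$ and $\mu_{H_j}$ in $I^i$. Then $\sum_i m^i=m(H)$ and $\mu_H(I^i)<m^i+1$. By Lemma \ref{l.semi}, for large $j$,
\[
m^i_j\le\mu_{H_j}(I^i)<m^i+1 .
\]
Both $m^i_j$ and $m^i$ are integers, so $m^i_j\le m^i$. Summing over $i$ and using \eqref{e.none}, we get $m(H_j)\le m(H)$. \qed

\subsection{Proof of Corollary \ref{c.sym}}\label{ss.sym}

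For $g$ near $g_0$, we identify the bundles of forms and of spinors isometrically with those of $g_0$, as in \cite{BG}. By the Weitzenb\"ock formulas, the Hodge Laplacian and the squared Dirac operator then have the form \eqref{e.H}. Their data depend continuously on $g$.

On the symmetric space $(X,g_0)$ the Hodge Laplacian has no positive eigenvalue (cf. \cite{Bo}). We recall the reason. A nonzero eigenspace contains a discrete series representation of the connected isometry group \cite{CM}. If $\nu$ is its infinitesimal character and $\varrho$ is the half-sum of positive roots, Kuga's lemma gives the eigenvalue $|\varrho|^2-|\nu|^2$. As $\nu$ is regular and integral, $|\nu|\ge|\varrho|$.

Since $X$ has infinite volume, it also carries no nonzero $L^2$-harmonic function. Hence $m(\Delta_{g_0})=0$, and Theorem \ref{t.main}(2) proves (1).

For the Hodge Laplacian of $g_0$ on forms of all degrees, $m$ equals the sum of the $L^2$-Betti numbers. By Theorem \ref{t.main}(2), this sum bounds $m$ for nearby metrics. By \cite{Dod}, the eigenvalue $0$ alone contributes this sum for every metric. So there is no other eigenvalue, which proves (2).

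By Goette and Semmelmann \cite{GS}, the Dirac operator of a symmetric space of noncompact type has an eigenvalue only if the compact dual has nonzero $\widehat A$-genus. In rank one this happens only for the complex projective spaces of even complex dimension. Theorem \ref{t.main}(2), applied to the squared Dirac operator, gives (3). \qed

\begin{rem}\label{r.sharp}
Two classical examples show the limits of these results. Let $\Sigma=\Gamma\backslash\mathbb H^2$ be a closed oriented hyperbolic surface.

(1) On the $k$-th power of the canonical bundle of $\mathbb H^2$, the operator $\nabla^*\nabla$ has $k$ eigenvalues, the Landau levels (cf. \cite{CH}). So every finite number of eigenvalues occurs in Theorem \ref{t.main}(1).

(2) Give $X=\mathrm{PSL}_2(\mathbb R)$ a left-invariant metric that is right-invariant under $\mathrm{PSO}(2)$. It covers the unit tangent bundle of $\Sigma$ with deck group $\Gamma$. Matrix coefficients of the discrete series give infinitely many eigenvalues of its Laplacian. So for general coverings with hyperbolic deck group, Corollary \ref{c.int}(1) cannot be improved to finiteness.
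\end{rem}

\begin{thebibliography}{BMM}

\bibitem[At]{At} M. F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976), 43--72.

\bibitem[Au]{Au} T. Austin, \emph{Rational group ring elements with kernels having irrational dimension}, Proc. London Math. Soc. 107 (2013), 1424--1448.

\bibitem[BMP]{BMP} W. Ballmann, M. Mukherjee and P. Polymerakis, \emph{On the spectrum of certain Hadamard manifolds}, SIGMA 19 (2023).

\bibitem[Be]{Be} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977), 249--276.

\bibitem[Bo]{Bo} A. Borel, \emph{The $L^2$-cohomology of negatively curved Riemannian symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985), 95--105.

\bibitem[BG]{BG} J.-P. Bourguignon and P. Gauduchon, \emph{Spineurs, op\'erateurs de Dirac et variations de m\'etriques}, Comm. Math. Phys. 144 (1992), 581--599.

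\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BS]{BS} J. Br\"uning and T. Sunada, \emph{On the spectrum of periodic elliptic operators}, Nagoya Math. J. 126 (1992), 159--171.

\bibitem[BMM]{BMM} E. I. Bunina, A. Miasnikov and K. Muliarchyk, \emph{The Strong Atiyah Conjecture for torsion-free subgroups of hyperbolic groups}, arXiv:2612.29630.

\bibitem[CGT]{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982), 15--53.

\bibitem[CH]{CH} A. Comtet and P. J. Houston, \emph{Effective action on the hyperbolic plane in a constant external field}, J. Math. Phys. 26 (1985), 185--191.

\bibitem[CM]{CM} A. Connes and H. Moscovici, \emph{The $L^2$-index theorem for homogeneous spaces of Lie groups}, Ann. of Math. 115 (1982), 291--330.

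\bibitem[Dod]{Dod} J. Dodziuk, \emph{De Rham--Hodge theory for $L^2$-cohomology of infinite coverings}, Topology 16 (1977), 157--165.

\bibitem[Don]{Don} H. Donnelly, \emph{Negative curvature and embedded eigenvalues}, Math. Z. 203 (1990), 301--308.

\bibitem[DG]{DG} H. Donnelly and N. Garofalo, \emph{Riemannian manifolds whose Laplacians have purely continuous spectrum}, Math. Ann. 293 (1992), 143--161.

\bibitem[En]{En} V. Enss, \emph{Asymptotic completeness for quantum mechanical potential scattering. I}, Comm. Math. Phys. 61 (1978), 285--291.

\bibitem[GS]{GS} S. Goette and U. Semmelmann, \emph{The point spectrum of the Dirac operator on noncompact symmetric spaces}, Proc. Amer. Math. Soc. 130 (2002), 915--923.

\bibitem[Gr]{Gr} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991), 263--292.

\bibitem[JL]{JL} S. Jitomirskaya and W. Liu, \emph{Noncompact complete Riemannian manifolds with dense eigenvalues embedded in the essential spectrum of the Laplacian}, Geom. Funct. Anal. 29 (2019), 238--257.

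\bibitem[KOS]{KOS} T. Kobayashi, K. Ono and T. Sunada, \emph{Periodic Schr\"odinger operators on a manifold}, Forum Math. 1 (1989), 69--79.

\bibitem[Ku]{Ku} P. Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc. 53 (2016), 343--414.

\bibitem[Li]{Li} P. A. Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. 5 (1993), 561--576.

\bibitem[L\"u]{Lu} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[Se]{Se} R. T. Seeley, \emph{Complex powers of an elliptic operator}, Proc. Sympos. Pure Math. 10 (1967), 288--307.

\bibitem[Su]{Su} T. Sunada, \emph{Group $C^*$-algebras and the spectrum of a periodic Schr\"odinger operator on a manifold}, Canad. J. Math. 44 (1992), 180--193.

\bibitem[Ta]{Ta} M. E. Taylor, \emph{Pseudodifferential operators}, Princeton University Press, 1981.

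\bibitem[Th]{Th} L. E. Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. 33 (1973), 335--343.

\bibitem[Xa]{Xa} F. Xavier, \emph{Convexity and absolute continuity of the Laplace--Beltrami operator}, Math. Ann. 282 (1988), 579--585.

\end{thebibliography}

\end{document}
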